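\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\Eb{{\mathbf E}}
\newcommand\Et{\widetilde{\mathbb E}}
\newcommand\ee{{\mathbf e}}
\newcommand\uu{{\mathbf u}}
\newcommand\vv{{\mathfrak v}}
\newcommand\hh{{\mathfrak h}}
\newcommand\cE{{\mathcal E}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\Tr{{\rm Tr}}
\newcommand\eps\varepsilon
\newcommand\half{\tfrac12}
\renewcommand\rho\varrho

\newtheorem{thm}{THEOREM}
\newtheorem{lem}{Lemma}

\begin{document}

\title{\bf Absence of Debye Screening in the Charge-Symmetric Quantum Coulomb Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that quantum fluctuations destroy exponential screening in the
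three-dimensional charge-symmetric gas of smeared charges, with Bose or
Boltzmann statistics. For this model, this settles a conjecture going back to
Brydges and Federbush. In the thermodynamic limit, at every temperature and
every coupling strength, the truncated density correlation is bounded below by
$|x|^{-6-\eta}$ at large distances, for any $\eta>0$. After averaging over
balls it is bounded below by a multiple of $|x|^{-6}$. At weak coupling the
constant reduces to the van der Waals amplitude predicted for a non-degenerate
plasma by Alastuey, Cornu and Martin. The proof needs no cluster expansion. It
combines a correlation inequality of Ginibre type with estimates on the
response of the gas at high imaginary frequencies.
\end{abstract}

\section{Introduction}

The decay of correlations in a Coulomb system is governed by a collective
effect: every charge is screened by a cloud of the opposite sign. For classical
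particles, the theory of Debye and H\"uckel predicts that correlations decay
exponentially, despite the long range of the interaction. This was proved at
high temperature and low density by Brydges and Federbush \cite{BF1}, and by
Imbrie \cite{I} for jellium.

Much less is known for quantum particles. In \cite{S}, Seiringer estimated the
number of pairs of particles in a small ball in terms of the relative entropy
with respect to the ideal gas, and deduced the exchange term in the free energy
of jellium at high density. Such estimates express that a weakly coupled gas
resembles the ideal gas at short distances. They leave open what happens at
large distances, where both the ideal gas and the mean-field theories of
screening are believed to be qualitatively wrong.

Indeed, it was suggested in \cite[Sect.~5]{BF2} that quantum Coulomb systems do
not screen exponentially. In the Feynman-Kac representation a particle is a
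charged loop with a fluctuating dipole moment, and these dipoles should produce
a van der Waals tail even in a fully ionized plasma. Alastuey and Martin
\cite{AM} and Cornu \cite{C1,C2} found by formal expansions that the particle
correlations of a multicomponent plasma decay like $|x|^{-6}$, and computed the
amplitude. On the rigorous side, Brydges and Seiler \cite{BS} excluded
exponential decay for certain imaginary-time correlations in lattice models,
and Brydges and Keller \cite{BK} proposed an approximate model together with a
strategy for the plasma itself. Fontaine \cite{Fo} showed that Debye-H\"uckel
theory is recovered in a combined classical and mean-field limit. Proving the
absence of exponential screening heads the list of open problems on quantum
systems in the review of Brydges and Martin \cite[Sect.~I.A]{BM}. To our
knowledge, it has not been proved for the equal-time position correlations of
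any quantum Coulomb gas.

In this paper we prove it for the charge-symmetric gas with Bose or Boltzmann
statistics, whose infinite-volume state was constructed by Fr\"ohlich and Park
\cite{FP1,FP2}. Our lower bounds have the predicted exponent, and they require
no smallness of the coupling. They are stated in Theorems~\ref{T1}
and~\ref{T2} in Section~\ref{model}.

The proof has two parts. The first is a correlation estimate, Theorem~\ref{T3}
in Section~\ref{corr}, which bounds the density correlation of the particles
from below by the {\it square} of the charge correlation of the loops. The
square prevents cancellations in the average over the shapes of the loops. This
estimate is an analogue of an inequality of Dunlop and Newman \cite{DN} for
classical rotators, and we prove it with Ginibre's duplicate variables
\cite{G1}. The second and main part shows that the charge correlation of the
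loops has a dipolar tail. The direct interaction of two loops is instantaneous
in imaginary time, whereas the response of the other particles is retarded, so
the two cannot cancel. The lack of screening in classical dipole gases
\cite{P,FS} is a precursor of this statement.

Charge symmetry and the positivity of the loop weights are essential for the
first part. Our results therefore do not cover fermions or jellium. We also do
not prove a matching upper bound.

\section{The Charge-Symmetric Coulomb Gas}\label{model}

We consider particles with charges $\pm\sqrt\alpha$, where $\alpha>0$, in units
in which $\hbar$ and the mass equal $1$. Without fermions a gas of point
charges is unstable, so the charges have to be smeared. We fix a real radial
Schwartz function $w$ on $\R^3$ with $\widehat w\geq0$ and $\int w=1$, and set
\begin{equation}
v=\alpha\, w*|\cdot|^{-1}\,,\qquad T=-\nabla\otimes\nabla v\,.
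\end{equation}
The potential $v$ is smooth and positive definite. By Newton's theorem,
$v(x)-\alpha/|x|$ and all its derivatives decay faster than any power. In
particular,
\begin{equation}\label{dip}
T(x)=\alpha|x|^{-3}\big(1-3\,\hat x\otimes\hat x\big)+O(|x|^{-\infty})\,,
\qquad \hat x=x/|x|\,.
\end{equation}
The $N$-particle Hamiltonian acts on $L^2((\R^3\times\{\pm1\})^N)$ as
\begin{equation}
H_N=\sum_{k=1}^N\Big(-\half\Delta_k+V(x_k/\lambda)\Big)
+\half\sum_{k,l=1}^N\sigma_k\sigma_l\,v(x_k-x_l)\,.
\end{equation}
The terms $k=l$ only shift the chemical potential. The container is described
by $V$ and has size $\lambda\geq 1$. We allow {\it hard walls}, meaning
Dirichlet conditions on a cube centered at the origin, as well as {\it soft
walls}, meaning that $V\geq0$ is smooth, vanishes near the origin, and equals
$|x|$ for large $|x|$.

At inverse temperature $\beta>0$ and fugacity $z$, the grand-canonical
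partition function is
\begin{equation}
Z=\sum_{N\geq0}z^N\,\Tr_{\rm sym}\,e^{-\beta H_N}\qquad\text{or}\qquad
Z=\sum_{N\geq0}\frac{z^N}{N!}\,\Tr\, e^{-\beta H_N}
\end{equation}
for Bose or Boltzmann statistics, respectively. We assume $0<z<1$ in the first
case and $z>0$ in the second. The density of the corresponding ideal gas is
\begin{equation}\label{rho0}
\rho_0=2\sum_\ell z^\ell(2\pi\ell\beta)^{-3/2}\,.
\end{equation}
Here and below, $\ell$ runs over all positive integers for Bose statistics,
while $\ell=1$ for Boltzmann statistics.

Let $\rho_\lambda(x)$ and $\rho^{(2)}_\lambda(x,y)$ be the one- and
two-particle densities of the Gibbs state, summed over the charges. The limits
\begin{equation}\label{defg}
\rho=\lim_{\lambda\to\infty}\rho_\lambda(x)\,,\qquad
g(x-y)=\lim_{\lambda\to\infty}\rho^{(2)}_\lambda(x,y)-\rho^2
\end{equation}
exist, are translation invariant, and do not depend on the walls. This goes
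back to \cite{FP1,FP2}, and a proof is included in Section~\ref{proof3}.

\begin{thm}[Absence of Exponential Screening]\label{T1}
For all $\alpha$, $\beta$ and $z$ as above, $g\geq0$. For every $\eta>0$ there
is an $R_0<\infty$ such that
\begin{equation}
g(x)\geq|x|^{-6-\eta}\qquad\text{for all }|x|\geq R_0\,.
\end{equation}
\end{thm}

The loss in the exponent disappears if we average. Let $B_r(x)$ be the ball of
radius $r$ centered at $x$, and let
\begin{equation}
\bar g_r(x)=\frac1{|B_r(0)|^2}\int_{B_r(0)}dy\int_{B_r(x)}dy'\,g(y-y')\,.
\end{equation}
We write $\omega_n=2\pi n/\beta$ for the Matsubara frequencies and
$[t]_+=\max\{t,0\}$.

\begin{thm}[Van der Waals Tail]\label{T2}
There is a constant $K$, depending only on $\beta$, $z$ and $w$, such that for
all $\alpha>0$ and $0<\eps\leq1/4$,
\begin{equation}\label{t2}
\liminf_{|x|\to\infty}|x|^6\,\bar g_{\eps|x|}(x)\geq
\frac{6\alpha^2\rho^4}{\rho_0^2}\sum_{n\geq1}\frac1{\omega_n^4}
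\left[1-\frac{K\alpha}{\eps^3\rho^2\omega_n^2}\right]_+^2>0\,.
\end{equation}
As $\alpha\to0$ with the other parameters fixed, this lower bound equals
\begin{equation}\label{amp}
\frac{\alpha^2\beta^4\rho^2}{240}\,\big(1+O(\alpha)\big)\,.
\end{equation}
\end{thm}

Thus the covariance of the particle numbers in two balls does not tend to zero
when their radii and their distance grow proportionally. Taking $\eps=1/4$, we
also see that $\int_{R\leq|x|\leq3R}g\geq cR^{-3}$ for some $c>0$ and all large
$R$. Hence $\int|x|^3g(x)\,dx=\infty$.

The leading term in (\ref{amp}) is the amplitude of the $|x|^{-6}$ tail that
the formal expansions give for a dilute, weakly coupled charge-symmetric plasma
\cite{AM,C2}, \cite[Chs.~IV and~VI]{BM}. In general units it carries a factor
$\hbar^4/m^2$, so the tail is a pure quantum effect.

\section{Correlation Estimate}\label{corr}

\subsection{The Gas of Loops}

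A {\it loop} of length $\ell$ is a continuous map
$\gamma:\R/\ell\beta\Z\to\R^3$. Let $\mathbb P_y^\ell$ be the law of the
Brownian bridge from $y$ to $y$ in time $\ell\beta$, and define
\begin{equation}
\nu_y=\sum_\ell z^\ell(2\pi\ell\beta)^{-3/2}\,\mathbb P_y^\ell\,,\qquad
\nu=\frac1\ell\int_{\R^3}dy\,\nu_y\,,\qquad \nu^\lambda=f_\lambda\nu\,,
\end{equation}
where $f_\lambda(\gamma)=\exp(-\int_0^{\ell\beta}V(\gamma(t)/\lambda)\,dt)$.
The measure $\nu$ is invariant under translations of space and time. The
measure $\nu^\lambda$ is finite, and $f_\lambda\to1$ pointwise as
$\lambda\to\infty$.

The functions $\vv_y(k)=(2\pi)^{-3/2}\,\widehat v(k)^{1/2}e^{-iky}$ span a real
Hilbert space $\mathfrak k\subset L^2(\R^3)$ in which
$(\vv_y,\vv_{y'})=v(y-y')$. The map $y\mapsto\vv_y$ is smooth, with bounded
derivatives. We represent the charge distribution of a loop by the vector
\begin{equation}
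q_\gamma\in\hh=L^2([0,\beta];\mathfrak k)\,,\qquad
q_\gamma(s)=\sum_{j=0}^{\ell-1}\vv_{\gamma(s+j\beta)}\,.
\end{equation}
Note that $\|q_\gamma\|^2\leq\beta\ell^2v(0)$. The Feynman-Kac formula and the
decomposition of permutations into cycles give (see \cite{G2} or
\cite[Ch.~V]{BM})
\begin{equation}\label{FK}
Z=\sum_{n\geq0}\frac1{n!}\sum_{\sigma_1,\dots,\sigma_n}\int
\prod_{i=1}^nd\nu^\lambda(\gamma_i)\,e^{-\|Q\|^2/2}\,,\qquad
Q=\sum_i\sigma_iq_{\gamma_i}\,.
\end{equation}
Let $\E$ denote the expectation in the resulting probability measure on finite
families of charged loops. The particles at time $s$ are the points
$\gamma_i(s+j\beta)$, which we also label as $x_k(s)$. Their configuration is a
stationary $\beta$-periodic process, whose correlations are the imaginary-time
correlations of the Gibbs state. They generate the potential
\begin{equation}
W(y,s)=(\vv_y,Q(s))=\sum_k\sigma_k\,v(y-x_k(s))\,.
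\end{equation}

For $h\in\hh$, let
\begin{equation}\label{defPhi}
\cE_h=e^{-\|h\|^2/2-(h,Q)}\,,\qquad\Phi_\lambda(h)=\E\,\cE_h\,.
\end{equation}
It follows directly from (\ref{FK}) that, for a function $F$ of $p$ loops and
of $Q$,
\begin{multline}\label{ins}
\E\sum_{i_1,\dots,i_p\ \rm distinct}F(\gamma_{i_1},\dots,\gamma_{i_p};Q)\\
=\sum_{\sigma_1,\dots,\sigma_p}\int\prod_{a=1}^pd\nu^\lambda(\gamma_a)\,
\E\big[\cE_h\,F(\gamma_1,\dots,\gamma_p;Q+h)\big]\,,
\end{multline}
where $h=\sum_a\sigma_aq_{\gamma_a}$.

Let $\phi$ be the centered Gaussian process on $\hh$ whose covariance is the
inner product, and let $\E_0$ be its expectation. Inserting
$e^{-\|Q\|^2/2}=\E_0\,e^{i\phi(Q)}$ into (\ref{FK}) yields the sine-Gordon
representation
\begin{equation}\label{SG}
\Phi_\lambda(h)=\langle\cos\phi(h)\rangle\,,\qquad
\langle\,\cdot\,\rangle=\frac1Z\,\E_0\Big[\,\cdot\,
\exp\Big(2\int\cos\phi(q_\gamma)\,d\nu^\lambda\Big)\Big]\,.
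\end{equation}
Here $\langle\,\cdot\,\rangle$ is an even probability measure. Since $Q$ and
$-Q$ have the same law, (\ref{defPhi}) and (\ref{SG}) imply
\begin{equation}\label{Phib}
e^{-\|h\|^2/2}\leq\Phi_\lambda(h)\leq1\,.
\end{equation}
Expanding at $h=0$ gives $\langle\phi(h)^2\rangle\leq\|h\|^2$. The first two
derivatives of $\Phi_\lambda$ therefore have norm at most $1$ on all of $\hh$.

\subsection{Statement of the Estimate}

For two loops $\gamma$ and $\gamma'$, define
\begin{align}\nonumber
P_\lambda(\gamma,\gamma')&=\half\big[\Phi_\lambda(q_\gamma-q_{\gamma'})
+\Phi_\lambda(q_\gamma+q_{\gamma'})\big]
=\langle\cos\phi(q_\gamma)\cos\phi(q_{\gamma'})\rangle\,,\\
S_\lambda(\gamma,\gamma')&=\half\big[\Phi_\lambda(q_\gamma-q_{\gamma'})
-\Phi_\lambda(q_\gamma+q_{\gamma'})\big]
=\langle\sin\phi(q_\gamma)\sin\phi(q_{\gamma'})\rangle\,.
\end{align}
By (\ref{ins}), $4P_\lambda$ is the pair density of the loops with respect to
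$\nu^\lambda\otimes\nu^\lambda$, and $-4S_\lambda$ is their charge correlation.

\begin{thm}[Correlation Estimate]\label{T3}
As $\lambda\to\infty$, the functions $\Phi_\lambda$, $P_\lambda$, $S_\lambda$
converge pointwise to translation invariant limits $\Phi$, $P$, $S$ that do not
depend on the walls. They satisfy
\begin{equation}\label{t3a}
P(\gamma,\gamma')-\Phi(q_\gamma)\Phi(q_{\gamma'})\geq\half S(\gamma,\gamma')^2\,.
\end{equation}
The limits (\ref{defg}) exist, $\rho=2\int\Phi(q_\gamma)\,d\nu_0$, and
\begin{equation}\label{t3b}
g(y-y')\geq4\iint\big[P(\gamma,\gamma')-\Phi(q_\gamma)\Phi(q_{\gamma'})\big]\,
d\nu_y\,d\nu_{y'}\geq2\iint S^2\,d\nu_y\,d\nu_{y'}\,.
\end{equation}
\end{thm}

The convergence and the positivity of the left side of (\ref{t3a}) are due to
Fr\"ohlich and Park. What we need in addition is the term $S^2$. It allows us
to bound $g$ from below by testing $S$ against any square integrable function
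of the two loops. We postpone the proof of Theorem~\ref{T3} to
Section~\ref{proof3}.

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}

Since the limit does not depend on the walls, we use soft walls throughout this
section. Constants called $K$ or $K_p$ depend only on $\beta$, $z$, $w$ and
$p$. Positive constants called $c$ or $C$ may also depend on $\alpha$ and on
other fixed parameters. No constant depends on $\lambda$ or on $R=|x|$.

\subsection{A Priori Bounds}

By (\ref{ins}) and $\Phi_\lambda\leq1$, every function $b\geq0$ of one loop
satisfies
\begin{equation}\label{pois}
\E\Big(\sum_ib(\gamma_i)\Big)^p\leq\sum_{\mathcal P}\prod_{I\in\mathcal P}
2\int b^{|I|}\,d\nu\,,
\end{equation}
where $\mathcal P$ runs over the partitions of $\{1,\dots,p\}$. We shall also
use the following two lemmas, which are proved in the appendix.

\begin{lem}[Moments]\label{L1}
For $F:\R^3\to\R$ and $1\leq p<\infty$,
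\begin{align}
\Big\|\sum_k|F(x_k(s))|\Big\|_{L^p(\E)}&\leq K_p\big(\|F\|_1+\|F\|_\infty\big)\,,
\label{l1a}\\
\Big\|\sum_k\sigma_kF(x_k(s))\Big\|_{L^p(\E)}&\leq
K_p\big(\|F\|_2+\|F\|_\infty\big)\,.\label{l1b}
\end{align}
\end{lem}

All derivatives of $v$ of order at least one lie in $L^2\cap L^\infty$. The
corresponding derivatives of $W/\alpha$ thus have bounded moments.

\begin{lem}[High Frequencies]\label{L2}
Let $f:\R^3\to\R^3$ be smooth and supported in a ball of radius $r\geq1$, with
$|f|\leq 1$ and $|\nabla f|\leq1$. Let $u(s)$ be $\sqrt{2/\beta}\cos\omega_ns$ or
$\sqrt{2/\beta}\sin\omega_ns$, with $n\geq1$. Then
\begin{equation}
\E\Big(\int_0^\beta ds\,u(s)\sum_kf(x_k(s))\cdot\nabla W(x_k(s),s)\Big)^2
\leq\frac{K\alpha^2r^3}{\omega_n^2}\,.
\end{equation}
\end{lem}

\subsection{Direct and Screening Terms}

For a continuous $Y:\R/\ell\beta\Z\to\R^3$, let $\partial_Y$ denote the
derivative with respect to $\gamma$ in the direction $Y$. Objects that belong
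to the second loop $\gamma'$ carry a prime. Set $d=\partial_Yq_\gamma$ and
$d'=\partial'_{Y'}q_{\gamma'}$. With $s_j=s+j\beta$ we have
\begin{align}
(d,Q)&=\int_0^\beta ds\sum_jY(s_j)\cdot\nabla W(\gamma(s_j),s)\,,\label{dQ}\\
(d,d')&=\int_0^\beta ds\sum_{j,j'}Y(s_j)\cdot
T\big(\gamma(s_j)-\gamma'(s_{j'})\big)Y'(s_{j'})\,.\label{dd}
\end{align}
Define
\begin{equation}
M(h;d,d')=\E\big[\cE_h\,(d,Q+h)(d',Q+h)\big]\,.
\end{equation}
By (\ref{defPhi}), the second derivative of $\Phi_\lambda$ at $h$ in the
directions $d$ and $d'$ is $M(h;d,d')-(d,d')\Phi_\lambda(h)$. Hence
\begin{equation}\label{Mb}
|M(h;d,d')|\leq2\|d\|\,\|d'\|
\end{equation}
for all $h,d,d'\in\hh$. Moreover, since
$S_\lambda=-\frac14\sum_{\sigma,\sigma'}\sigma\sigma'\,
\Phi_\lambda(\sigma q_\gamma+\sigma'q_{\gamma'})$,
\begin{equation}\label{basic}
\partial_Y\partial'_{Y'}S_\lambda=(d,d')\,P_\lambda
-\frac14\sum_{\sigma,\sigma'}M(\sigma q_\gamma+\sigma'q_{\gamma'};d,d')\,.
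\end{equation}
The first term on the right is the direct dipole interaction, which is of order
$R^{-3}$ for loops at distance $R$. The second describes the screening by the
gas. Our task is to show that it does not cancel the first.

\subsection{Regularity of the Screening Term}

Let $R=|x|\geq2$ and $\ee=x/R$. Take $\gamma=\xi$ and $\gamma'=x+\xi'$, where
$\xi$ and $\xi'$ are independent Brownian bridges from $0$ to $0$ in time
$\beta$, with expectation $\Eb$. We regard $\gamma$ and $\gamma'$ as the paths
of two additional, {\it tagged} particles with charges $\sigma$ and $\sigma'$,
which do not feel the walls. With $h=\sigma q_\gamma+\sigma'q_{\gamma'}$, write
$\Et[\,\cdot\,]=\Eb\,\E[\cE_h\,\cdot\,]$. Since $\|h\|^2\leq4\beta v(0)$, the
weight has bounded moments:
\begin{equation}\label{wt}
\E\,\cE_h^p=e^{(p^2-p)\|h\|^2/2}\,\Phi_\lambda(ph)\leq C_p\,.
\end{equation}
The gradients of the total potential at the tagged particles, in the direction
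$\ee$, are
\begin{align}\nonumber
A(s)&=\ee\cdot\nabla W(\gamma(s),s)+\sigma'\,\ee\cdot\nabla v(\gamma(s)-\gamma'(s))\,,\\
A'(s)&=\ee\cdot\nabla W(\gamma'(s),s)+\sigma\,\ee\cdot\nabla v(\gamma'(s)-\gamma(s))\,.
\end{align}
They have bounded moments by Lemma~\ref{L1}. Let $m(s,t)=\Et[A(s)A'(t)]$. The
next lemma gives a Taylor expansion of $m$ on either side of the diagonal. It
asserts no decay of $m$ in $R$, and none will be needed.

\begin{lem}\label{L3}
Fix $n\geq1$. There are coefficients $m_j(t)$ with $|m_j(t)|\leq CR^{1/2}$ such
that, for $\beta/4\leq s<t\leq3\beta/4$,
\begin{equation}\label{l3}
\Big|m(s,t)-\sum_{j=0}^{n-1}m_j(t)(s-t)^j\Big|\leq
C\big(R^{1/2}|s-t|^n+R^{-7/2}\big)\,.
\end{equation}
The same holds, with other coefficients, for $m(t,s)$ in place of $m(s,t)$.
\end{lem}

\begin{proof}
We treat $m(s,t)$. For $m(t,s)$, interchange the two tagged particles in what
follows.

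Let $L=R^8$ and split $v=v_1+v_2$, where $v_1=v\,\theta(\cdot/L)$ and $\theta$
is a smooth radial function that equals $1$ on $B_{1/2}(0)$ and is supported in
$B_1(0)$. The derivatives of $v_1$ of order at least two are bounded by
$C(1+|y|)^{-3}$. Those of $v_2$ of order at least one have norm at most
$CL^{-1/2}$ in $L^2\cap L^\infty$. Let $W_2$ be defined like $W$, with $v_2$ in
place of $v$. We write the potential energy of all particles, including the
tagged ones, as $U_1+U_2$, where $U_2$ is the interaction through $v_2$ and
$U_1$ contains $v_1$ and the walls.

\smallskip\noindent{\it Step 1. A bound on local quantities.}
Call a particle {\it relevant} if $|x_k(s)-\gamma(s)|\leq(n+1)L$. Let $\Theta$
be the maximum, over the relevant particles, of
\begin{multline}
1+|x_k(s)-x_k(0)|+\sum_{l:\,|x_l(s)-x_k(s)|\leq L}\big(1+|x_l(s)-x_k(s)|\big)^{-3}\\
+\sum_{1\leq|\kappa|\leq n}\Big(|\partial^\kappa W(x_k(s),s)|
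+L^{1/2}|\partial^\kappa W_2(x_k(s),s)|
+\int_0^s|\partial^\kappa W(x_k(s'),s')|\,ds'\Big)\,.
\end{multline}
We claim that
\begin{equation}\label{Theta}
\Et\,\Theta^p\leq C_pR\qquad\text{for every }p<\infty\,.
\end{equation}

Call a random field on $\R^3$ {\it tame} if every moment under $\E$ of its
maximal modulus on a unit cube is bounded, uniformly in the cube. By
(\ref{l1b}) and Sobolev's inequality, $\partial^\kappa W$ and
$L^{1/2}\partial^\kappa W_2$ are tame for $|\kappa|\geq1$, uniformly in the time
argument. By (\ref{l1a}), so is
$(\ln L)^{-1}\sum_{|x_l(s)-y|\leq L}(1+|x_l(s)-y|)^{-3}$. By (\ref{pois}), so
is the sum of the diameters of those loops that have a particle within distance
$1$ of $y$ at time $s$.

If $F$ is tame and $0<\vartheta<1$, then $\sup_y(1+|y|)^{-\vartheta}|F(y)|$ has
bounded moments, as one sees by summing a high power over all unit cubes.
Applied to the diameters, this shows that the paths of all relevant particles
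lie in a ball around the origin whose radius, divided by $L$, has bounded
moments. Consequently $\Theta$ is at most $L^\vartheta\ln L$ times a random
variable with bounded moments under $\Eb\,\E$. (The tagged particles add only
bounded terms and their own Gaussian displacements.) Since $\vartheta$ is
arbitrary, (\ref{Theta}) follows from (\ref{wt}) and H\"older's inequality.

\smallskip\noindent{\it Step 2. Commutators.}
Fix the number $N$ of untagged particles and their charges. On functions of the
$N+2$ positions, let $H=-\half\Delta+U_1+U_2$. Let $\cO_0$ be multiplication by
the function $A$ with $v$ replaced by $v_1$, and define
\begin{equation}
\cO_{j+1}=\big[-\half\Delta+U_1,\cO_j\big]\,.
\end{equation}
For a differential operator $\cO=\sum_\kappa F_\kappa\partial^\kappa$, introduce
the function
\[
|\cO|_p=\sum_\kappa\sum_{|\kappa'|\leq p}|\partial^{\kappa'}F_\kappa|
\]
on configuration space. The sums run over multi-indices in all $3(N+2)$
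variables, and we evaluate this function at the configuration at time $s$. By
the Leibniz rule,
\begin{equation}\label{leib}
|F\cO|_p\leq C_p|F|_p|\cO|_p\,,\qquad\big|[\Delta,\cO]\big|_p\leq C_p|\cO|_{p+2}\,,
\end{equation}
with constants independent of $N$. Moreover,
\begin{equation}\label{comm}
[U_i,F\partial^\kappa]=-F\sum_{0\neq\kappa'\leq\kappa}\binom\kappa{\kappa'}
(\partial^{\kappa'}U_i)\,\partial^{\kappa-\kappa'}\,.
\end{equation}

Induction shows that $\cO_j$ has order at most $j$. It also shows that a
derivative $\partial^{\kappa'}F_\kappa$ of one of its coefficients vanishes
unless all particles occurring in $\kappa$ and $\kappa'$ are within distance
$(j+1)L$ of the first tagged particle. For $j\leq n$ these particles are
relevant. For a relevant particle $k$, the bounds on $v_1$ and the definition
of $\Theta$ give $|\nabla_kU_1|_p\leq C_p\Theta$ for every $p$. Hence
(\ref{leib}) and (\ref{comm}) yield
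\begin{equation}\label{Oj}
|\cO_j|_p\leq C_p\,\Theta^{j+1}\,,\qquad0\leq j\leq n\,.
\end{equation}
Up to a sign, a derivative of $U_2$ is a derivative of $W_2$ (plus the
contribution of the tagged particles) if it involves one particle, and a
derivative of $v_2$ if it involves two. It vanishes if it involves more.
Therefore
\begin{equation}\label{Oerr}
\big|[U_2,\cO_j]\big|_0\leq CL^{-1/2}\Theta^{j+2}\quad(j\leq n)\,,\qquad
|A-\cO_0|\leq CL^{-1/2}\Theta\,.
\end{equation}

\smallskip\noindent{\it Step 3. Time derivatives.}
If we undo the decomposition into cycles, $\Et$ becomes a superposition, with
positive weights, of Feynman-Kac measures for $H$ on paths from an initial
configuration $X_0$ to a permuted configuration $X_1$. The superposition runs
over $N$, the charges, the permutation, and the untagged positions in $X_0$.
For one such measure, let
\[
\psi_s=e^{-sH}(\,\cdot\,,X_0)\,,\qquad
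\widetilde\psi_s=e^{-(t-s)H}A'\,e^{-(\beta-t)H}(\,\cdot\,,X_1)\,.
\]
These are Schwartz functions, by the Feynman-Kac formula, since $U_1+U_2\geq 0$
has bounded derivatives of all positive orders. Let $\Omega_s(\cO)$ be the
superposition of the numbers $\int\widetilde\psi_s\,\cO\psi_s$. Then
$m(s,t)=\Omega_s(A)$, and
\begin{equation}\label{deriv}
\frac{d}{ds}\int\widetilde\psi_s\,\cO\psi_s=\int\widetilde\psi_s\,[H,\cO]\psi_s\,.
\end{equation}

Up to a constant factor, $\psi_s(X)$ is the average of $e^{-\mathcal S}$ over
a Brownian bridge $\Xi$ from $0$ to $0$ in time $s$, where
\[
\mathcal S=\frac{|X-X_0|^2}{2s}+\int_0^s(U_1+U_2)
\Big(X_0+\frac{s'}s(X-X_0)+\Xi(s')\Big)\,ds'\,.
\]
As $s\geq\beta/4$, every $X$-derivative of $\mathcal S$ of order between $1$
and $n$ that involves only relevant particles is bounded by $C\Theta$. The
corresponding derivatives of $e^{-\mathcal S}$ are thus bounded by
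$C\Theta^ne^{-\mathcal S}$. For each of the operators $\cO$ in (\ref{Oj}) and
(\ref{Oerr}), the superposition therefore converges absolutely, and
\[
|\Omega_s(\cO)|\leq C\,\Et\big[\,|\cO|_0\,\Theta^n\,|A'(t)|\,\big]\,.
\]
By Schwarz's inequality and (\ref{Theta}), this is $O(R^{1/2})$ for the
operators in (\ref{Oj}), and $O(L^{-1/2}R^{1/2})=O(R^{-7/2})$ for those in
(\ref{Oerr}). Using (\ref{deriv}) in integrated form, we conclude that
$\Omega_s(\cO_j)$ is Lipschitz in $s$ for $j<n$, and
\[
m(s,t)=\Omega_s(\cO_0)+O(R^{-7/2})\,,\qquad
\frac d{ds}\Omega_s(\cO_j)=\Omega_s(\cO_{j+1})+O(R^{-7/2})\,.
\]
Repeated integration from $t$ to $s$ gives (\ref{l3}), with
$m_j(t)=\lim_{s\uparrow t}\Omega_s(\cO_j)/j!$.
\end{proof}

\subsection{The Pointwise Bound}

We keep the notation of the previous subsection. Retaining only loops of length
one in (\ref{t3b}), we have $g(x)\geq c\,\Eb\,S^2$. For
$a\in C_c^\infty((0,\beta)^2)$, consider the test function
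\[
G_a=\iint\partial_s^2\partial_t^2a(s,t)\,\big(\ee\cdot\xi(s)\big)
\big(\ee\cdot\xi'(t)\big)\,ds\,dt\,.
\]
The covariance of $\ee\cdot\xi$ is the Dirichlet Green's function of
$-\partial_s^2$, so $\Eb\,G_a^2=\|\partial_s\partial_ta\|_2^2$. We claim that
\begin{multline}\label{ptid}
\Eb[G_aS_\lambda]=\Eb\Big[P_\lambda\int_0^\beta a(s,s)\,
\ee\cdot T(\gamma(s)-\gamma'(s))\ee\,ds\Big]\\
-\frac14\sum_{\sigma,\sigma'}\iint a(s,t)\,m(s,t)\,ds\,dt\,.
\end{multline}
For $a(s,t)=u_1(s)u_2(t)$ this is Gaussian integration by parts, followed by
(\ref{basic}) with $Y=u_1\ee$ and $Y'=u_2\ee$. Here we use that
$(d,Q+h)=\int u_1A$, because $\nabla v(0)=0$. The general case follows by
linearity and density.

Given $\eta>0$, let $\tau=R^{-\eta/4}$ and fix an integer $n\geq16/\eta$. We
choose
\[
a(s,t)=a_1(t)\,a_2\big((s-t)/\tau\big)\,.
\]
Here $a_1\geq0$ is smooth, supported in $[\beta/3,2\beta/3]$, and has integral
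$1$. The function $a_2\in C_c^\infty(-1,1)$ is even and satisfies
\begin{equation}\label{mom}
a_2(0)=1\,,\qquad\int_0^1t^ja_2(t)\,dt=0\quad\text{for }0\leq j<n\,.
\end{equation}
The $n$ moment conditions can be met by adjusting $a_2$ on $1/2<|t|<1$. Let $R$
be so large that $\tau<\beta/12$.

In the region $s<t$ of the last integral in (\ref{ptid}), we integrate first
over $s$. The polynomial in (\ref{l3}) drops out by (\ref{mom}). In the region
$t<s$ we integrate first over $t$, and expand both $m(s,t)$ and $a_1(t)$ around
$t=s$. Again all terms of degree less than $n$ drop out. Thus the screening
term in (\ref{ptid}) is bounded by $C(R^{1/2}\tau^n+R^{-7/2})\leq CR^{-7/2}$.

The direct term sees only $a(s,s)=a_1(s)$. Outside an event of probability
$O(R^{-\infty})$, both bridges stay in $B_{\sqrt R}(0)$. Then (\ref{dip}) gives
$\ee\cdot T(\gamma(s)-\gamma'(s))\ee\leq-\alpha R^{-3}$ for large $R$. Since $T$
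is bounded and $e^{-2\beta v(0)}\leq P_\lambda\leq1$ by (\ref{Phib}), the direct
term is at most $-cR^{-3}$.

It follows that $|\Eb[G_aS_\lambda]|\geq cR^{-3}$ for large $R$, uniformly in
$\lambda$. We let $\lambda\to\infty$ and use Schwarz's inequality, together with
$\Eb\,G_a^2\leq C\tau^{-3}$. This gives
\[
g(x)\geq c\,\Eb\,S^2\geq c\,\tau^3R^{-6}=c\,R^{-6-3\eta/4}\,,
\]
which proves Theorem~\ref{T1}.

\subsection{Test Functions on Large Balls}

For Theorem~\ref{T2} we have to work at a fixed frequency, and Lemma~\ref{L2}
will take the place of Lemma~\ref{L3}. Let $r=\eps R$, $B=B_r(0)$ and
$B'=B_r(x)$. Let $\cL$ and $\cL'$ be the sets of loops contained in $B$ and
$B'$, respectively, and let $I(x)=|B|^2\bar g_r(x)$. Since
$\ell\,\nu=\int dy\,\nu_y$, Theorem~\ref{T3} gives
\begin{equation}\label{Ib}
I(x)\geq4\iint_{\cL\times\cL'}\ell\ell'
\big[P-\Phi(q_\gamma)\Phi(q_{\gamma'})\big]\,d\nu\,d\nu
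\geq2\iint_{\cL\times\cL'}S^2\,d\nu\,d\nu\,.
\end{equation}
We let $R\to\infty$ along a sequence that realizes the limit inferior in
(\ref{t2}). We may assume that $I(x)$ stays bounded, since otherwise there is
nothing to prove.

Let $\chi=\chi_1(\cdot/r)$, where $0\leq\chi_1\leq1$ is a fixed smooth radial
function with compact support in the open unit ball. Let $\cM$ be the set of
loops that meet the support of $\chi$. A loop in $\cM$ of diameter $D$ has
$|\gamma(0)|\leq r+D$, and $D\geq cR$ if the loop is not in $\cL$. All joint
moments of $\ell$ and $D$ under $\nu_0$ are finite. Hence, for every $p$,
\begin{equation}\label{bad}
\int_\cM\ell^p\,d\nu\leq CR^3\,,\qquad
\int_{\cM\setminus\cL}\ell^p\,d\nu=O(R^{-\infty})\,.
\end{equation}

Let $\uu$ be an $\R^3$-valued trigonometric polynomial of period $\beta$. To
use Lemma~\ref{L2}, we would like to deform the loops in the direction
\[
\widetilde Y(t)=\uu(t)\chi(\gamma(t))\,.
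\]
This direction is too rough for integration by parts. We therefore set
$J=\lceil R^{7/4}\rceil$ and $\delta=\beta/J$, and let $Y$ be the linear
interpolation of $\widetilde Y$ between the times $t_k=k\delta$. We use the
norm $\|Y\|_*^2=\ell\int_0^{\ell\beta}|Y|^2$, for which
$\|\partial_Yq_\gamma\|\leq C\|Y\|_*$. Both $\|Y\|_*$ and
$\|\widetilde Y\|_*$ are at most $C\ell$, and they vanish outside $\cM$.

\begin{lem}\label{L4}
There is a function $G_\uu$ of one loop, linear in $\uu$ and vanishing outside
$\cM$, such that
\begin{equation}\label{ibp}
\int\partial_YF\,d\nu=\int G_\uu F\,d\nu
\end{equation}
whenever $F$ is continuously differentiable in the supremum norm, and $F$ and
its derivative are bounded by a polynomial in $\ell$. Moreover,
\begin{gather}
\|G_\uu\|_{L^2(\nu)}\leq\big(\half\rho_0|B|\big)^{1/2}\,
\|\dot\uu\|_{L^2(0,\beta)}+CR^{11/8}\|\uu\|_\infty\,,\label{Gn}\\
\int\|Y-\widetilde Y\|_*^2\,d\nu\leq CR^{-1/2}\,,\qquad
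\int\|Y-\widetilde Y\|_*\,d\nu\leq CR^{5/4}\,.\label{YY}
\end{gather}
\end{lem}

\begin{proof}
For fixed $\ell$, a loop is the linear interpolation of the points
$y_k=\gamma(t_k)$, $k\in\Z/\ell J\Z$, plus independent bridges on the
intermediate intervals. Under $\nu$, the points have a density proportional to
$e^{-\mathcal A}$, where $\mathcal A=\sum_k|y_{k+1}-y_k|^2/(2\delta)$. In these
variables $\partial_Y=\sum_kY_k\cdot\nabla_{y_k}$, with
$Y_k=\uu(t_k)\chi(y_k)$. Hence (\ref{ibp}) holds with
$G_\uu=Y\cdot\nabla\mathcal A-\operatorname{div}Y$. Two further integrations by
parts give
\[
\int G_\uu^2\,e^{-\mathcal A}=\int\Big[Y\cdot(\nabla\otimes\nabla\mathcal A)Y
+{\rm tr}\big((\nabla Y)^2\big)\Big]e^{-\mathcal A}\,,
\]
that is,
\begin{equation}\label{G2}
\int G_\uu^2\,d\nu=\int\sum_k\Big[\delta^{-1}|Y_{k+1}-Y_k|^2
+\big(\uu(t_k)\cdot\nabla\chi(y_k)\big)^2\Big]\,d\nu\,.
\end{equation}

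Let $b_\ell=\ell^{-1}z^\ell(2\pi\ell\beta)^{-3/2}$, so that
$\sum_\ell\ell b_\ell=\rho_0/2$. On loops of length $\ell$, the point
$\gamma(t)$ is distributed according to $b_\ell$ times Lebesgue measure, and
\begin{equation}\label{inc}
\int|\chi(\gamma(t))-\chi(\gamma(t'))|^2\,d\nu\leq3b_\ell|t-t'|\,
\|\nabla\chi\|_2^2\leq Cb_\ell|t-t'|R\,.
\end{equation}
Write
\[
Y_{k+1}-Y_k=\big(\uu(t_{k+1})-\uu(t_k)\big)\chi(y_k)
+\uu(t_{k+1})\big(\chi(y_{k+1})-\chi(y_k)\big)\,.
\]
The first summand alone contributes at most $\half\rho_0|B|\,\|\dot\uu\|_2^2$
to (\ref{G2}). The second summand and the last term in (\ref{G2}) each
contribute at most $CJR\|\uu\|_\infty^2\leq CR^{11/4}\|\uu\|_\infty^2$. The
triangle inequality now gives (\ref{Gn}).

By (\ref{inc}), we also have
$\int\|Y-\widetilde Y\|_*^2\,d\nu\leq C(\delta^2R^3+\delta R)\leq CR^{-1/2}$.
The second bound in (\ref{YY}) follows from Schwarz's inequality and
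(\ref{bad}).
\end{proof}

\subsection{The Averaged Bound}

Let $\uu=u\,\ee$, where $u$ is as in Lemma~\ref{L2} and $\ee$ is now any unit
eigenvector of $1-3\,\hat x\otimes\hat x$, with eigenvalue $\zeta\in\{1,-2\}$.
Define $Y'$, $\widetilde Y'$, $G'_\uu$ and $\cM'$ as above, with
$\chi(\cdot-x)$ in place of $\chi$. We claim that
\begin{equation}\label{key}
\Big|4\iint_{\cL\times\cL'}G_\uu G'_\uu\,S\,d\nu\,d\nu
-\frac{\zeta\alpha\rho^2}{R^3}\Big(\int\chi\Big)^2\Big|
\leq\frac{K\alpha^2r^3}{\omega_n^2}+o(R^3)\,.
\end{equation}

By (\ref{bad}), (\ref{Gn}) and $|S|\leq1$, we may extend the integral to all
pairs of loops, with an error $O(R^{-\infty})$. By (\ref{ibp}), it then becomes
the limit of $\iint\partial_Y\partial'_{Y'}S_\lambda\,d\nu\,d\nu$ as
$\lambda\to\infty$. The integrand is supported in $\cM\times\cM'$ and bounded by
$C\ell\ell'$, so we may replace $\nu$ by $\nu^\lambda$ without changing the
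limit. Write $d_\gamma=\partial_Yq_\gamma$ and
$d'_\gamma=\partial_{Y'}q_\gamma$, and let
\[
\mathcal X=\sum_i(d_{\gamma_i},Q)\,,\qquad
\mathcal X'=\sum_i(d'_{\gamma_i},Q)\,.
\]
Equations (\ref{basic}) and (\ref{ins}) give
\begin{multline}\label{three}
4\iint\partial_Y\partial'_{Y'}S_\lambda\,d\nu^\lambda d\nu^\lambda
=4\iint(d_\gamma,d'_{\gamma'})P_\lambda\,d\nu^\lambda d\nu^\lambda\\
-\E[\mathcal X\mathcal X']
+\sum_\sigma\int M(\sigma q_\gamma;d_\gamma,d'_\gamma)\,d\nu^\lambda\,.
\end{multline}
The last integrand is supported in $\cM\cap\cM'\subset\cM\setminus\cL$. By
(\ref{Mb}) and (\ref{bad}), the last term is $O(R^{-\infty})$.

Next consider the screening term $\E[\mathcal X\mathcal X']$. Let
$\widetilde d$ and $\widetilde{\mathcal X}$ be defined with $\widetilde Y$ in
place of $Y$. From (\ref{ins}), (\ref{Mb}) and (\ref{YY}) we obtain
\[
\E(\mathcal X-\widetilde{\mathcal X})^2\leq
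8\Big(\int\|d-\widetilde d\,\|\,d\nu\Big)^2+4\int\|d-\widetilde d\,\|^2\,d\nu
\leq CR^{5/2}\,.
\]
By (\ref{dQ}), $\widetilde{\mathcal X}$ is exactly the random variable in
Lemma~\ref{L2} with $f=\chi\ee$, and this $f$ is admissible for large $R$. The
same applies to $\mathcal X'$. Therefore
\[
|\E[\mathcal X\mathcal X']|\leq K\alpha^2r^3\omega_n^{-2}+o(R^3)\,,
\]
uniformly in $\lambda$.

The direct term in (\ref{three}) converges to
$4\iint(d_\gamma,d'_{\gamma'})P\,d\nu\,d\nu$. Pairs outside $\cL\times\cL'$ can
be removed or restored at a cost $O(R^{-\infty})$. On $\cL\times\cL'$ the loops
are at least $R/2$ apart, so the bilinear form (\ref{dd}) is bounded by
$CR^{-3}\|Y\|_*\|Y'\|_*$. Replacing $Y$ and $Y'$ by $\widetilde Y$ and
$\widetilde Y'$ thus costs $O(R^{5/4})$, by (\ref{YY}) and (\ref{bad}).
Replacing $P$ by $\Phi(q_\gamma)\Phi(q_{\gamma'})$ costs at most
$CR^{-3}I(x)$, by (\ref{Ib}). To evaluate what remains, note that
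\[
2\int\Phi(q_\gamma)\sum_jF(\gamma(s+j\beta))\,d\nu=\rho\int F
\]
for every $s$ and every $F\in C_c(\R^3)$, since both sides are the limit of
$\E\sum_kF(x_k(s))$. As $\int_0^\beta u^2=1$, the direct term equals
\[
\rho^2\iint\chi(y)\chi(y'-x)\,\ee\cdot T(y-y')\ee\,dy\,dy'+o(R^3)
=\frac{\zeta\alpha\rho^2}{R^3}\Big(\int\chi\Big)^2+o(R^3)\,.
\]
Here we used (\ref{dip}) and the mean value property of harmonic functions.
This proves (\ref{key}).

\smallskip
It remains to sum over the frequencies. Fix $n_0$, and let $\uu$ run through
the $6n_0$ functions $u\,\ee$ with $n\leq n_0$ and $\ee$ in an orthonormal
eigenbasis of $1-3\,\hat x\otimes\hat x$. The functions $\dot\uu/\omega_n$ are
orthonormal. By (\ref{Gn}) and linearity in $\uu$, the map
$\mathcal G:\R^{6n_0}\to L^2(\nu)$ that sends the basis vectors to the
functions $G_\uu/\omega_n$ satisfies
$\|\mathcal G\|^2\leq\half\rho_0|B|(1+o(1))$. The same holds for the analogous
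map $\mathcal G'$. Regard the restriction of $S$ to $\cL\times\cL'$ as a
Hilbert-Schmidt kernel. The sum of the squares of the diagonal entries of
$\mathcal G^*S\,\mathcal G'$ is at most
$\|\mathcal G\|^2\|\mathcal G'\|^2\|S\|_{\rm HS}^2$. Together with (\ref{Ib})
this gives
\[
I(x)\geq\frac{1-o(1)}{2\rho_0^2|B|^2}\sum_\uu\frac1{\omega_n^4}
\Big(4\iint_{\cL\times\cL'}G_\uu G'_\uu\,S\,d\nu\,d\nu\Big)^2\,.
\]
We insert (\ref{key}). For each $n$ the six values of $\zeta^2$ add up to $12$.
Also $|\zeta|\geq1$ and $r^3R^3\leq\eps^{-3}|B|^2$. With
$\bar\chi=|B|^{-1}\int\chi$, which does not depend on $R$, we arrive at
\[
\liminf_{|x|\to\infty}\frac{R^6I(x)}{|B|^2}\geq
\frac{6\alpha^2\rho^4}{\rho_0^2}\sum_{n=1}^{n_0}\frac1{\omega_n^4}
\left[\bar\chi^2-\frac{K\alpha}{\eps^3\rho^2\omega_n^2}\right]_+^2\,.
\]
Here $K$ is the constant of Lemma~\ref{L2}, which depends neither on $\chi_1$
nor on $n_0$. Letting $\bar\chi\to1$ and $n_0\to\infty$ yields the first
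inequality in (\ref{t2}).

Finally, (\ref{Phib}) gives $e^{-\beta\ell^2v(0)/2}\leq\Phi(q_\gamma)\leq1$.
Hence $\rho>0$, so the bound is strictly positive. It also follows that
$\rho=\rho_0(1+O(\alpha))$ as $\alpha\to0$. Since
$6\sum_{n\geq1}\omega_n^{-4}=\beta^4/240$, we obtain (\ref{amp}). The proof of
Theorem~\ref{T2} is complete.

\section{Proof of Theorem~\ref{T3}}\label{proof3}

\subsection{A Positive Bilinear Form}

For a finite measure $\mu\leq\nu$, define $\langle\,\cdot\,\rangle_\mu$ as in
(\ref{SG}), with $\mu$ in place of $\nu^\lambda$ and with normalization
$Z_\mu$. Take two independent copies $\phi_1$ and $\phi_2$ of the field, and let
$\phi_\pm=(\phi_1\pm\phi_2)/2$. Under the Gaussian measure, $\phi_+$ and
$\phi_-$ are independent and identically distributed. We have
\begin{align}\nonumber
\cos\phi_1+\cos\phi_2&=2\cos\phi_+\cos\phi_-\,,\\ \nonumber
\cos\phi_1-\cos\phi_2&=-2\sin\phi_+\sin\phi_-\,,\\
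\sin\phi_1+\sin\phi_2&=2\sin\phi_+\cos\phi_-\,.\label{trig}
\end{align}
For bounded real functions $F_1$ and $F_2$ of the field, let
$\mathcal B(F_1,F_2)$ be the expectation of $F_1(\phi_+)F_2(\phi_-)$ in the
product of two copies of $\langle\,\cdot\,\rangle_\mu$. Using the first line of
(\ref{trig}) and expanding the exponential, we find
\[
\mathcal B(F_1,F_2)=\frac1{Z_\mu^2}\sum_{n\geq0}\frac{4^n}{n!}
\int\prod_{i=1}^nd\mu(\gamma_i)\prod_{a=1,2}
\E_0\Big[F_a(\phi_+)\prod_{i=1}^n\cos\phi_+(q_{\gamma_i})\Big]\,.
\]
Thus $\mathcal B$ is symmetric and positive semidefinite.

Given $h,h'\in\hh$, choose $F_1=\sin\phi(h)\sin\phi(h')$ and
$F_2=\cos\phi(h)\cos\phi(h')$. The other two lines of (\ref{trig}), together
with $\langle\sin\phi(h)\rangle_\mu=0$, show that
\[
\mathcal B(F_1,F_1)=\half\langle\cos\phi(h);\cos\phi(h')\rangle_\mu\,,\qquad
\mathcal B(F_1,F_2)=\half\langle\sin\phi(h)\sin\phi(h')\rangle_\mu\,,
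\]
where the semicolon denotes the covariance. Since $\mathcal B(F_2,F_2)\leq1$,
Schwarz's inequality for $\mathcal B$ gives
\begin{equation}\label{DN}
\langle\cos\phi(h);\cos\phi(h')\rangle_\mu\geq
\half\langle\sin\phi(h)\sin\phi(h')\rangle_\mu^2\,.
\end{equation}

\subsection{Thermodynamic Limit}

We follow the monotonicity argument of \cite{FP1}. Let $\mu_0\leq\mu_1\leq\nu$
be finite, and let $\mu_t=\mu_0+t(\mu_1-\mu_0)$. Then
\[
\frac d{dt}\langle\cos\phi(h)\rangle_{\mu_t}
=2\int\langle\cos\phi(h);\cos\phi(q_\gamma)\rangle_{\mu_t}\,d(\mu_1-\mu_0)\,.
\]
The integrand lies in $[0,1]$, by (\ref{DN}). Hence
$\langle\cos\phi(h)\rangle_\mu$ increases with $\mu$, by at most twice the mass
that is added. Define $\Phi(h)$ as its supremum over all finite $\mu\leq\nu$.
This function is translation invariant and makes no reference to the walls. For
every finite $\mu\leq\nu$,
\[
\Phi(h)\geq\Phi_\lambda(h)\geq\langle\cos\phi(h)\rangle_{f_\lambda\mu}
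\longrightarrow\langle\cos\phi(h)\rangle_\mu\qquad(\lambda\to\infty)\,.
\]
Thus $\Phi_\lambda\to\Phi$. The convergence of $P_\lambda$ and $S_\lambda$
follows, and (\ref{DN}) becomes (\ref{t3a}).

By (\ref{ins}) and the invariance of $\nu^\lambda$ and $q_\gamma$ under time
shifts by $\beta$, the particle densities are
\begin{align*}
\rho_\lambda(y)&=2\int f_\lambda(\gamma)\,\Phi_\lambda(q_\gamma)\,d\nu_y\,,\\
\rho^{(2)}_\lambda(y,y')&=4\iint f_\lambda(\gamma)f_\lambda(\gamma')
P_\lambda(\gamma,\gamma')\,d\nu_y\,d\nu_{y'}\\
&\quad+2\sum_{j,j'\geq1}z^{j+j'}\iint f_\lambda(\gamma)\,\Phi_\lambda(q_\gamma)\,
d\mathcal W^{j\beta}_{y,y'}\,d\mathcal W^{j'\beta}_{y',y}\,.
\end{align*}
The last line occurs only for bosons and counts pairs of particles on the same
loop. In it, $\mathcal W^t_{y,y'}$ is the conditional Wiener measure, whose
mass is the heat kernel, and $\gamma$ is the concatenation of the two paths.
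All terms converge by dominated convergence, and the last one is non-negative
by (\ref{Phib}). Subtracting $\rho^2$ and using (\ref{t3a}), we obtain
(\ref{t3b}). This completes the proof of Theorem~\ref{T3}.

\appendix
\section{Appendix}

By stationarity, all estimates at a single time may be proved at $s=0$. We drop
the time argument and write $\mathcal N(F)=\sum_k|F(x_k)|$.

\begin{proof}[Proof of Lemma~\ref{L1}]
For $b(\gamma)=\sum_j|F(\gamma(j\beta))|$ and an integer $p\geq 1$, H\"older's
inequality gives $\int b^p\,d\nu\leq K_p\|F\|_p^p$. Hence (\ref{pois}) yields
\begin{equation}\label{NF}
\E\,\mathcal N(F)^p\leq K_p\|F\|_1\big(\|F\|_1+\|F\|_\infty\big)^{p-1}\,,
\end{equation}
which implies (\ref{l1a}).

Now let $b(\gamma)=\sum_jF(\gamma(j\beta))$. As in the derivation of (\ref{SG}),
\[
\E\,e^{\sum_i\sigma_ib(\gamma_i)}=\frac1Z\,\E_0\exp\int
\big(e^{b+i\phi(q_\gamma)}+e^{-b-i\phi(q_\gamma)}\big)\,d\nu^\lambda\,.
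\]
The real part of the integrand is $2\cosh b\,\cos\phi(q_\gamma)$, which is at
most $2\cos\phi(q_\gamma)+2(\cosh b-1)$. The left side is therefore bounded by
$\exp(2\int(\cosh b-1)\,d\nu)$. By homogeneity we may assume
$\|F\|_2+\|F\|_\infty=t_0$, where $t_0=\half|\ln z|$ for Bose statistics and
$t_0=1$ for Boltzmann statistics. Then
\[
\cosh b-1\leq\ell\,e^{t_0\ell}\sum_jF(\gamma(j\beta))^2\,,
\]
and the $\nu$-integral of the right side is at most $K$. The same bound holds
for $-F$. This proves (\ref{l1b}).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L2}]
Let $A=\sum_kf(x_k)\cdot\nabla W(x_k)$, regarded as a multiplication operator.
On the $N$-particle sector, $A$ and its gradient are bounded by a polynomial in
$N$. Let $\psi_a$ be the eigenfunctions of the operators $H_N$, with energies
$E_a$ and Gibbs weights $p_a$, and write $E_{ba}=E_b-E_a$. For
$0\leq t\leq\beta$,
\[
\E[A(s)A(s+t)]=\sum_{a,b}p_a|A_{ab}|^2e^{-tE_{ba}}\,.
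\]
Since $\int_0^\beta u(s)u(s+t)\,ds=\cos\omega_nt$, it follows that
\begin{equation}\label{sumrule}
\E\Big(\int_0^\beta uA\,ds\Big)^2=\sum_{a,b}|A_{ab}|^2
\frac{(p_a-p_b)E_{ba}}{E_{ba}^2+\omega_n^2}
\leq\frac1{\omega_n^2}\,\E\sum_k|\nabla_kA|^2\,.
\end{equation}
In the last step we used $(p_a-p_b)E_{ba}\geq0$ and the standard $f$-sum rule
\[
\sum_b|A_{ab}|^2E_{ba}=\half\sum_k\int|\nabla_kA|^2|\psi_a|^2\,.
\]

It remains to show that $\E\sum_k|\nabla_kA|^2\leq K\alpha^2r^3$. We measure
positions from the center of the ball that supports $f$. Differentiation gives
\begin{equation}\label{grad}
\nabla_kA=\nabla f(x_k)\,\nabla W(x_k)+(\nabla\otimes\nabla W)(x_k)\,f(x_k)
+\sigma_k\Psi(x_k)\,,
\end{equation}
where $\Psi(y)=\sum_lT(y-x_l)f(x_l)$.

Cover $B_{2r}(0)$ by at most $Kr^3$ disjoint unit cubes. The number of
particles in each cube has a bounded second moment, and $W^{1,4}$ embeds into
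$L^\infty$ on a cube. By Schwarz's inequality, any smooth random field $F$
therefore satisfies
\begin{equation}\label{sob}
\E\sum_{|x_k|\leq2r}|F(x_k)|^2\leq Kr^{3/2}
\Big(\E\int_{B_{4r}(0)}\big(|F|^4+|\nabla F|^4\big)\Big)^{1/2}\,.
\end{equation}
For $F=\nabla W$ and $F=\nabla\otimes\nabla W$, the right side is at most
$K\alpha^2r^3$, by (\ref{l1b}). This takes care of the first two terms in
(\ref{grad}).

The field $\Psi$ is obtained from $4\pi\alpha\sum_lw(\cdot-x_l)f(x_l)$ by
applying the Fourier multiplier $k\otimes k/|k|^2$. Its entries are products of
Riesz transforms, which are bounded on $L^4(\R^3)$ \cite{St}. Let
$F_y=(|w|+|\nabla w|)(y-\cdot)\,1_{B_r(0)}$. Then (\ref{NF}) gives
\[
\E\int_{\R^3}\big(|\Psi|^4+|\nabla\Psi|^4\big)
\leq K\alpha^4\int\E\,\mathcal N(F_y)^4\,dy
\leq K\alpha^4\int\|F_y\|_1\,dy\leq K\alpha^4r^3\,.
\]
Hence (\ref{sob}) is at most $K\alpha^2r^3$ for $F=\Psi$ as well.

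For $|y|>2r$ we use $|\Psi(y)|\leq K\alpha|y|^{-3}\mathcal N(1_{B_r(0)})$. By
(\ref{l1a}), the particles in this region contribute at most
\[
K\alpha^2\,\big\|\mathcal N(1_{B_r(0)})\big\|_{L^4(\E)}^2\,
\big\|\mathcal N(|y|^{-6}1_{|y|>2r})\big\|_{L^2(\E)}\leq K\alpha^2r^3\,.
\]
Together with (\ref{sumrule}), this proves the lemma.
\end{proof}

\end{document}
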